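\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\allowdisplaybreaks
\begin{document}
\title[Cavity collapse onto smooth links]{Cavity collapse onto smooth links in three-dimensional rotational free-boundary Euler flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

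\begin{abstract}
We prove that a cavity in a bounded three-dimensional ideal liquid can collapse in finite time, from smooth data, onto an arbitrary smooth link. The terminal domain, the surface tension $\sigma\ge0$ and a smooth positive line density of concentrating kinetic energy are prescribed freely, with no symmetry. The flow may be rotational. The circulations of all material loops can be prescribed, provided that the loops which shrink to points have zero circulation. This condition is also necessary when the vorticity stays bounded in $L^p$ for some $p>1$. If vortex lines cross the cavity wall, the vorticity of our solutions blows up at the rate $(T-t)^{-1/2}|\log(T-t)|^{1/4}$. Every smooth divergence-free field that is irrotational near the link occurs as a terminal velocity, and we show that this fails for general smooth fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
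\tableofcontents

\section{Introduction}

An empty tube inside an ideal liquid can close along its whole length at a single instant. Luo and Yang \cite{LY1} proved this for axisymmetric potential flows. In their theorem the tube closes on a round circle inside a solid torus of revolution, and the kinetic energy ends up evenly spread along the circle. We show that none of these restrictions is needed, and we determine which distributions of vorticity are compatible with such a collapse.

The liquid occupies a bounded domain $\Omega_t\subset\R^3$ and obeys
\begin{equation}\label{eq:euler}
\begin{cases}
\partial_tv+v\cdot\nabla v+\nabla p=0,\quad \dv v=0&\text{in }\Omega_t,\\
p=\sigma\mathcal H,\quad \mathcal V_{\partial\Omega_t}=v\cdot n&\text{on }\partial\Omega_t.
\end{cases}
\end{equation}
The constant $\sigma\ge0$ is the surface tension, $n$ is the outward normal, $\mathcal H=\dv_{\partial\Omega_t}n$, and $\mathcal V_{\partial\Omega_t}$ is the normal speed. We write $\omega=\curl v$ and $v^\flat=v\cdot dx$, and $\widetilde v$ for the extension of $v$ by zero.

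\subsection{Main results}

Let $\Omega_*\subset\R^3$ be a bounded connected open set with smooth boundary. Let $\gamma\subset\Omega_*$ be a link, that is, a nonempty finite disjoint union of smooth embedded closed curves, parametrized by arclength $s$. Choose a smooth orthonormal normal frame $e_1,e_2$ and use the coordinates
\[
x=\gamma(s)+re_r,\qquad e_r=e_1(s)\cos\theta+e_2(s)\sin\theta,\qquad r<r_0.
\]

\begin{definition}
The \emph{label manifold} $M$ is obtained from $\overline{\Omega_*}\setminus\gamma$ by attaching the tori $\partial_-M=\{\xi=0\}$, with $(\xi,\theta,s)$, $\xi=r^2$, as smooth coordinates. Put $\partial_+M=\partial\Omega_*$. The \emph{meridian} $m_s\subset\partial_-M$ is the circle on which $s$ is constant.

A \emph{smooth solution} on $[0,T)$ is a smooth family of embeddings $X(t):M\to\R^3$ such that $\overline{\Omega_t}=X(t)(M)$ and $v=X_t\circ X^{-1}$ solve \eqref{eq:euler}. Write $\Gamma_\pm(t)=X(t)(\partial_\pm M)$. The solution \emph{collapses onto} $\gamma$ if, as $t\uparrow T$, $X(t,0,\theta,s)\to\gamma(s)$ uniformly and $\Gamma_+(t)$ stays away from $\gamma$. It \emph{carries} a smooth one-form $\alpha$ on $M$ if $X(t)^*v^\flat-\alpha$ is exact.
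\end{definition}

Thus $\oint_C\alpha$ is the circulation of the material loop labelled by $C$. By Kelvin's theorem every smooth solution carries some $\alpha$. Flows with a single-valued potential carry $\alpha=0$.

\subsubsection{Collapse with prescribed geometry, energy and circulation}

\begin{theorem}\label{thm:main}
Let $\sigma\ge0$, let $\mathcal E\in C^\infty(\gamma)$ be positive, and let $\alpha$ be a smooth one-form on $M$ with
\begin{equation}\label{eq:meridian}
\oint_{m_s}\alpha=0\qquad\text{for every }s.
\end{equation}
Then there is a smooth solution on a finite interval $[0,T)$ which carries $\alpha$, collapses onto $\gamma$, and has the following properties as $t\uparrow T$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \textbf{Geometry.} The outer boundary converges smoothly to $\partial\Omega_*$. There is a function
\begin{equation}\label{eq:law}
a(t,s)=2^{3/4}\Big(\frac{\mathcal E(s)}\pi\Big)^{1/4}\frac{(T-t)^{1/2}}{|\log(T-t)|^{1/4}}\Big(1+O\big(|\log(T-t)|^{-1/2}\big)\Big)
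\end{equation}
such that, for all $k$ and all $\epsilon>0$,
\begin{equation}\label{eq:shape}
\|X(t)-\gamma(s)-a(t,s)e_r\|_{C^k(\partial_-M)}\le C_{k,\epsilon}(T-t)^{1-\epsilon}.
\end{equation}
\item \textbf{Energy concentration.} There is a divergence-free field $u_T\in L^2(\Omega_*)$, smooth off $\gamma$, such that $\widetilde v(t)\to\mathbf 1_{\Omega_*}u_T$ in $L^p(\R^3)$ for $1\le p<2$, and
\begin{equation}\label{eq:conc}
\tfrac12|\widetilde v(t)|^2dx\overset*\rightharpoonup\tfrac12\mathbf 1_{\Omega_*}|u_T|^2dx+\mathcal E(s)\,ds|_\gamma .
\end{equation}
\item \textbf{Vorticity.} We have $|\omega(t,x)|\le C/\dist(x,\gamma)$, and
\[
a\,|\omega\cdot n|\circ X\longrightarrow|d\alpha(\partial_\theta,\partial_s)|\qquad\text{uniformly on }\partial_-M.
\]
If the limit is not identically zero, then $\|\omega(t)\|_{L^\infty}\asymp(T-t)^{-1/2}|\log(T-t)|^{1/4}$.
\end{enumerate}
\end{theorem}

For example, the vorticity blows up if $\alpha=\cos\theta\,ds$ near $\partial_-M$. The terminal velocity can be prescribed in place of $\alpha$.

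\begin{theorem}\label{thm:terminal}
Let $u_*\in C^\infty(\overline{\Omega_*})$ be divergence free, with $\curl u_*=0$ near $\gamma$. For every $\sigma\ge0$ and every positive $\mathcal E\in C^\infty(\gamma)$, the form $\alpha$ and the solution in Theorem~\ref{thm:main} can be chosen so that $u_T=u_*$.
\end{theorem}

No Taylor sign condition is imposed on $u_*$, even when $\sigma=0$.

\begin{remark}
Estimate \eqref{eq:shape} gives $a\mathcal H\to-1$ on $\Gamma_-(t)$, and hence $\|\mathcal H\|^2_{L^2(\Gamma_-)}\sim2\pi\int_\gamma a^{-1}ds$. For a circle of length $L_*$, with $\alpha=0$ and $\mathcal E=E_c/L_*$, we recover the collapse law, the $L^2$ curvature law and the energy limit of \cite[Theorem~1.1]{LY1}. We do not pursue the $H^{3/2}$ curvature asymptotics of that theorem. We also do not prescribe the Jacobian of $X$, or treat densities $\mathcal E$ with zeros.
\end{remark}

\subsubsection{Obstructions}

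Neither \eqref{eq:meridian} nor the restriction on $u_*$ can simply be dropped.

\begin{theorem}\label{thm:obstruction}
Let a smooth solution carry $\alpha$ and collapse onto $\gamma$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $\sup_{t<T}\|\omega(t)\|_{L^p(\Omega_t)}<\infty$ for some $p>1$, then \eqref{eq:meridian} holds.
\item Suppose that $X(t)$ converges uniformly to a map $X_T$ which takes the interior of $M$ diffeomorphically onto $\Omega_*\setminus\gamma$. Suppose also that $(X,X_t)\to(X_T,u_*\circ X_T)$ in $C^1_{\rm loc}$ of the interior, where $u_*\in C^2(\Omega_*)$. Then $\curl u_*$ is tangent to $\gamma$.
\end{enumerate}
\end{theorem}

The vorticity in Theorem~\ref{thm:main} is bounded in $L^p$ for $p<2$. Hence \emph{a smooth one-form is carried by a collapsing solution with vorticity bounded in some $L^p$, $p>1$, if and only if it satisfies \eqref{eq:meridian}}. Part (ii) excludes, for instance, a nonzero rigid rotation as terminal velocity.

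\subsection{Relation to previous work}

\subsubsection{Cavity collapse}
The closest result is \cite{LY1}. From it we take the problem, the link between the collapse rate and the concentrated energy, the plan of solving away from the singular time, and the use of Hopf's lemma for the outer Taylor coefficient. The sequel \cite{LY2} constructs rotational flows with the same collapse law and with blow-up of the vorticity gradient. Chen, Walsh and Wheeler \cite{CWW} construct imploding hollow vortices in the plane. In the splash singularities of \cite{Castro,CSsplash}, the boundary touches itself while its curvature stays bounded.

\subsubsection{Slender cavities}
The logarithm in \eqref{eq:law} is familiar from the asymptotic theory of bubble pinch-off \cite{Gordillo}. Our flux equation \eqref{eq:flux} is a version, for curved tubes, of the nonlocal slender-body equation of Eggers, Fontelos, Leppinen and Snoeijer \cite{Eggers}. Truncation of high frequencies is a known way to invert slender-body operators \cite{MoriOhm}; see also \cite{Ohm} for the Laplace equation. The oscillators \eqref{eq:modes} describe the azimuthal vibrations found by Schmidt, Keim, Zhang and Nagel \cite{Schmidt}.

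\subsubsection{Local theory and energy methods}
Constructing a singular solution by compactness from the singular time goes back at least to Merle \cite{Merle}. Using a very accurate approximate solution to beat a crude growth rate is the method of \cite{BW,Grenier}. We use Alinhac's good unknown \cite{Alinhac}, the linearized energy of \cite{Lindblad,SZ1}, and time derivatives combined with div--curl estimates as in \cite{CS,Schweizer}. The smoothing in Section~\ref{sec:approx} is in the spirit of Nash and Moser.

Apart from standard elliptic theory and functional analysis, we quote only the local theory, in the $C^\infty$ form also used in \cite[Section~3.2]{LY1}. \emph{A smooth divergence-free field on a smooth bounded connected domain generates a smooth solution of \eqref{eq:euler} for a short time if $\sigma>0$, or if $\sigma=0$ and $\partial_np<0$ on the boundary.} See \cite[Theorems~1.1 and~1.2]{CS}, and \cite{IPTT,SZ1,SZ2} for higher regularity.

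\subsection{Mechanism and proof strategy}

The equations are reversible. Until Section~\ref{sec:proofs} we therefore let a cavity open from $\gamma$ at $t=0$, and we put $L=\log(1/t)$. To leading order the flow is generated by a line source on $\gamma$ of strength $2\pi q(t,s)$.

\smallskip\noindent\emph{Step 1. Solve for the flux.} Different cross-sections interact at relative order $1/L$, which is too large to be an error term. We solve a nonlocal equation for $q$ with frequencies cut off at $t^{-\delta}$. All remaining errors are smaller by a power of $t$.

\smallskip\noindent\emph{Step 2. Remove the errors to infinite order.} The terminal flow map is singular at $\partial_-M$, so transporting labels from $t=0$ would not give smooth vorticity at the cavity wall. We normalize the labels on the wall at $t=0$ and transport the nearby labels from a positive time. This couples all orders of a formal expansion. We instead solve a smoothed system by the Schauder--Tychonoff theorem. The power of $t$ gained in Step~1 pays for the smoothing, and the residual is $O(t^N)$ for every $N$.

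\smallskip\noindent\emph{Step 3. Pass to an exact solution.} With such a residual, any fixed power of $1/t$ may be lost in lower order terms. Only the top order growth rate must be $O(1/t)$. This follows from pointwise bounds on the velocity gradient and the Taylor coefficient, and one argument covers all $\sigma\ge0$.

\smallskip\noindent\textbf{Organization of the paper.} Sections~\ref{sec:linear}, \ref{sec:approx} and~\ref{sec:energy} carry out these steps. Section~\ref{sec:proofs} proves the three theorems.

\section{Line potentials and the linearized dynamics}\label{sec:linear}

\subsection{The Green potential and the flux equation}

Let $G>0$ be the Dirichlet Green function of $-\Delta$ in $\Omega_*$, and set
\[
\G\mu(x)=-2\pi\int_\gamma G(x,\gamma(s'))\mu(s')\,ds'.
\]

\begin{lemma}\label{lem:green}
There is a linear operator $K$ on $C^\infty(\gamma)$ such that, near $\gamma$,
\begin{equation}\label{eq:green}
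\big|(r\partial_r)^i\partial_\theta^j\partial_s^l(\G\mu-\mu\log r-K\mu)\big|\le Cr(1+|\log r|)\|\mu\|_{C^{i+j+l+2}}.
\end{equation}
The operators $K_0=K$ and $K_{j+1}=[\partial_s,K_j]$ satisfy
\begin{equation}\label{eq:Klog}
\|K_j\mu\|_\infty\le C_j\log\lambda\,\big(\|\mu\|_\infty+\lambda^{-1}\|\partial_s\mu\|_\infty\big),\qquad\lambda\ge2.
\end{equation}
\end{lemma}

\begin{proof}
Put $y=(r\cos\theta,r\sin\theta)$. For small $y,z$ we have $|x-\gamma(s+z)|^2=r^2+\zeta^2$, where $\zeta/z$ is a smooth function of $(s,y,z)$ equal to one at $y=0$, $z=0$. Localize to small $z$ and use $\zeta$ as the variable of integration. Up to an operator whose kernel is smooth in $(s,y,s')$, the potential $\G\mu$ equals
\[
-\frac12\int\frac{\psi(s,y,\zeta)\,d\zeta}{\sqrt{r^2+\zeta^2}}
=\psi(s,y,0)\log r+\frac12\int\psi_\zeta\,\sgn\zeta\,\log\big(|\zeta|+\sqrt{\zeta^2+r^2}\big)d\zeta .
\]
Here $\psi$ is $\mu(s+z)$ times a smooth compactly supported function, and $\psi(s,0,0)=\mu(s)$. The last logarithm is $\log|2\zeta|+\kappa(\zeta/r)$, where $(\zeta\partial_\zeta)^i\kappa\in L^1(\R)$ for all $i$. Dropping $\kappa$ and setting $y=0$ in the smooth factors produces the error in \eqref{eq:green}.

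Return to the variable $z$, and integrate by parts against the smooth function $\log|2\zeta/z|$. This gives
\begin{align*}
K\mu(s)={}&k_0(s)\mu(s)+\int\partial_z\big(k_1(s,z)\mu(s+z)\big)\sgn z\,\log|z|\,dz\\
&+\int k_2(s,z)\mu(s+z)\sgn z\,dz+\int_\gamma k_3(s,s')\mu(s')\,ds',
\end{align*}
with smooth $k_i$, and with $k_1,k_2$ supported in small $z$. Commutation with $\partial_s$ preserves this form. To obtain \eqref{eq:Klog}, split the first integral at $|z|=1/\lambda$ and integrate by parts where $|z|>1/\lambda$.
\end{proof}

Let $J=\chi_0(-it^\delta\partial_s)$, where $\chi_0\in C_c^\infty(\R)$ is real, even and equal to one near zero. By \eqref{eq:Klog} with $\lambda=t^{-\delta}$, we can fix $\delta>0$ so that for large $L$, in the operator norm of $C^0(\gamma)$,
\begin{equation}\label{eq:KJ}
\|KJ\|\le L/16,\qquad\|K_j\partial_L^iJ\|\le C_{ij}L.
\end{equation}
Put $q_0=(2\mathcal E/\pi)^{1/2}$.

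\begin{proposition}\label{prop:flux}
For small $t$ there is a smooth positive solution of
\begin{equation}\label{eq:flux}
(\log a+KJ)q_t=-\frac{q^2}{2a^2},\qquad a^2=2\int_0^tq\,dt',
\end{equation}
such that, for all $i,j\ge0$,
\begin{equation}\label{eq:qbounds}
q=L^{-1/2}q_0+O(L^{-1}),\qquad q_L=-\tfrac12L^{-3/2}q_0+O(L^{-2}),\qquad\partial_L^i\partial_s^jq_L=O(L^{-3/2}).
\end{equation}
\end{proposition}

\begin{proof}
Let $\langle q\rangle(L)=\int_0^\infty e^{-l}q(L+l)\,dl$. Then $a^2=2t\langle q\rangle$ and $\langle q\rangle=q+\langle q_L\rangle$, and \eqref{eq:flux} becomes
\begin{equation}\label{eq:fluxL}
\big(L-\log(2\langle q\rangle)-2KJ\big)q_L=-\frac{q^2}{2\langle q\rangle}.
\end{equation}
Seek $q_L=-\frac12L^{-3/2}(q_0+g)$, so that
\[
q=L^{-1/2}(q_0+\mathcal Ag),\qquad\mathcal Ag(L)=\tfrac12L^{1/2}\int_L^\infty l^{-3/2}g(l)\,dl.
\]
The equation reads $g=\mathcal Ag+2L^{-1}KJg+R(g)$, where
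\[
R(g)=\frac2LKJq_0+\frac{\log(2\langle q\rangle)}L(q_0+g)-(q_0+\mathcal Ag)\frac{\langle q_L\rangle}{\langle q\rangle}.
\]
Use the norm $|g|_*=\sup_{L\ge L_0}L^{1/2}\|g(L)\|_\infty$. The two linear terms have norms at most $1/2$ and $1/8$. The function $KJq_0$ is bounded in every $C^j$. On the unit ball, both $|R(g)|_*$ and the Lipschitz constant of $R$ are $O(L_0^{-1/2}\log L_0)$. For large $L_0$ the right side is therefore a contraction of that ball, with constant $3/4$.

Differentiate the Picard iterates $g_n$, starting from zero, $j$ times in $s$. The highest derivative appears through the linearization of the contraction. The other terms are bounded by \eqref{eq:KJ} and induction on $j$. Thus $|\partial_s^jg_{n+1}|_*\le\frac34|\partial_s^jg_n|_*+C_j$, and $|\partial_s^jg|_*<\infty$ for all $j$. The operator on the left of \eqref{eq:fluxL} has an inverse of norm at most $2/L$ on $C^0(\gamma)$. Differentiating \eqref{eq:fluxL} and using \eqref{eq:KJ} now gives the last bound in \eqref{eq:qbounds} by induction.
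\end{proof}

We record three consequences. The radius and its acceleration satisfy
\begin{equation}\label{eq:beta}
a=(2q_0t)^{1/2}L^{-1/4}\big(1+O(L^{-1/2})\big),\qquad\beta:=-\frac{a_{tt}}a=\frac{1+O(1/L)}{4t^2}.
\end{equation}
The bound $O(1/L)$ persists under $t\partial_t$ and $\partial_s$, so $\beta$ is positive and decreasing in $t$. Finally,
\begin{equation}\label{eq:bern0}
\partial_t\big((\log a+K)q\big)-\frac{q^2}{2a^2}=K(1-J)q_t,
\end{equation}
and every derivative of the right side is $O(t^N)$ for all $N$.

\subsection{Weighted classes and the Dirichlet problem}

Extend $r$ to a smooth positive function on $\overline{\Omega_*}\setminus\gamma$, with $r\ge r_0$ outside the tube. Fix a cutoff $0\le\chi(\xi)\le1$, supported in the tube and equal to one near $\xi=0$. For $0<t\le t_0$, with $t_0$ small, the formula
\[
r^2=\xi+\chi(\xi)a(t,s)^2,
\]
with $\theta,s$ unchanged, defines a diffeomorphism
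\[
X_0(t):M\to U_t:=\overline{\Omega_*}\setminus\{r<a\},
\]
equal to the identity outside the tube. Its velocity is $V=\chi qr^{-1}e_r$. We use $X_0$ to identify functions and vector fields on $M$ and on $U_t$. The time derivative on $M$ then becomes $D=\partial_t+V\cdot\nabla$, where $\nabla$ is the Euclidean gradient on $U_t$. We write $(\nabla W)_{ij}=\partial_jW_i$.

Put $\varrho=(\xi+t)^{1/2}$. Let $Z$ range over the following vector fields on $(0,t_0]\times M$:
\[
t\partial_t,\qquad\chi\varrho^2\partial_\xi,\qquad\chi\partial_\theta,\qquad\chi\partial_s,\qquad(1-\chi)\partial_{x_i}.
\]
Let $\|f\|_k$ be the sum of the suprema of all $Z$ derivatives of $f$ of order at most $k$. Define
\[
S^\nu=\{f:\ \|t^{\epsilon-\nu}f\|_k<\infty\text{ for all }k\ge0\text{ and }\epsilon>0\}.
\]
Vector fields are measured by their Cartesian components on $U_t$. On $\partial M$ only tangential derivatives are used. Near $\gamma$, the fields $Z$ and the Eulerian fields $t\partial_t,r\partial_r,\partial_\theta,\partial_s$ are combinations of one another with coefficients in $S^0$, so they define the same classes. We have
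\begin{equation}\label{eq:rules}
\begin{gathered}
S^\nu S^{\nu'}\subset S^{\nu+\nu'},\qquad r,\ (r/\varrho)^{\pm1}\in S^0,\qquad r^{-1}\in S^{-1/2},\\
\nabla(r^jS^\nu)\subset r^{j-1}S^\nu,\qquad DS^\nu\subset S^{\nu-1}.
\end{gathered}
\end{equation}
For $\nu>0$, integration from $t=0$ maps $S^{\nu-1}$ to $S^\nu$ if it is performed at a fixed point of $\partial M$, or at fixed $x$. The latter is possible because $U_t$ decreases with $t$. Lemma~\ref{lem:green} gives
\begin{equation}\label{eq:V}
\nabla\G q-V\in S^0,\qquad\text{hence}\qquad\dv V,\ \curl V\in r^{-1}S^0.
\end{equation}

We say that a statement ``$f\in S^\nu$ implies $g\in S^{\nu'}$'' holds \emph{with finite loss} if there is an integer $d$ with the following property. For all $k$ and $\epsilon$, the seminorm $\|t^{\epsilon-\nu'}g\|_k$ is bounded by a nondecreasing function of one seminorm of $f$ of order $k+d$, and this function does not depend on $t_0$. It is essential that $d$ is independent of $k$. The rules above hold with finite loss, and so does any finite composition of such statements.

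\begin{lemma}\label{lem:dirichlet}
If $r^2\Delta\varphi\in S^\nu$ and $\varphi|_{\partial U_t}\in S^\nu$, then $\varphi\in S^\nu$, with finite loss.
\end{lemma}

\begin{proof}
Integrating first along $\gamma$ gives $\int_{U_t}|x-x'|^{-1}r(x')^{-2}dx'\le CL^2$. By the maximum principle,
\[
\sup_{U_t}|\varphi|\le\sup_{\partial U_t}|\varphi|+CL^2\sup_{U_t}|r^2\Delta\varphi|.
\]
After dilation of a ball $B(x,r(x)/C)$ to unit size, the boundary of $U_t$ is uniformly smooth. Let $|\cdot|_l$ be the supremum of the $C^{l,1/2}$ norms on these dilated balls. Schauder's estimates give
\[
|\varphi|_{l+2}\le C_lL^2\big(|r^2\Delta\varphi|_l+|\varphi|_{\partial U_t}|_{l+2}\big).
\]
This controls $\chi\varrho^2\partial_\xi$, $\chi\partial_\theta$ and $(1-\chi)\partial_{x_i}$, which are combinations of the fields $r\partial_{x_i}$ with coefficients in $S^0$.

The remaining fields, $t\partial_t$ and $\chi\partial_s$ on $M$, are tangent to the boundary. Their commutators with $r\partial_{x_i}$ are again such combinations. Their iterated commutators with $r^2\Delta$ are therefore second order operators in $r\nabla$ with coefficients in $S^0$. Apply the last estimate to derivatives of $\varphi$ along these two fields, and induct on the number of derivatives. The index $l$ does not increase, so the loss is finite.
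\end{proof}

\subsection{An approximate inverse of the linearized system}

The unknowns are a potential $\varphi$, a displacement $W$, and a vector field $B$ tangent to $\partial U_t$. Set
\[
\mathcal L(\varphi,W,B)=\Big(r^2\Delta\varphi,\ \ t^{1/2}(DW-W\cdot\nabla V+B-\nabla\varphi),\ \ t(D\varphi+W\cdot DV)|_{\partial M}\Big).
\]

\begin{proposition}\label{prop:inverse}
There is a linear map $\mathcal R:f=(f_1,f_2,f_3)\mapsto(\varphi,W,B)$, with $B$ tangent to $\partial U_t$, such that for $\nu\in\{\frac14,\frac12\}$ and $f\in S^\nu$ we have, with finite loss,
\[
\varphi\in S^\nu,\qquad W\in S^{\nu+1/2},\qquad B\in S^{\nu-1/2},\qquad\mathcal L\mathcal Rf-f\in S^{\nu+1/2}.
\]
\end{proposition}

\begin{proof}
Solve $r^2\Delta\varphi_1=f_1$ with boundary values $\int_0^tf_3\,dt'/t'$. Then $\varphi_1\in S^\nu$ and
\[
g:=t^{-1/2}f_2+\nabla\varphi_1\in S^{\nu-1/2}.
\]
On $\partial_-M$ expand $a\,g\cdot e_r=\sum_mg_m(t,s)e^{im\theta}$. This function belongs to $S^\nu$.

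\emph{Step 1. The nonzero modes.} For $m\ne0$ consider
\begin{equation}\label{eq:modes}
\partial_t\eta_m=g_m-|m|\psi_m,\qquad\partial_t\psi_m=\beta\eta_m.
\end{equation}
Since $\beta$ decreases, $E_m=(\beta|\eta_m|^2+|m||\psi_m|^2)^{1/2}$ satisfies $\partial_tE_m\le\beta^{1/2}|g_m|$. The right side is integrable at zero, so there is a unique solution with $E_m(0+)=0$. Let $E_{m,j}$ be the same expression for $\partial_s^j(\eta_m,\psi_m)$. Differentiation of \eqref{eq:modes} gives
\[
t\partial_tE_{m,j}\le C|\partial_s^jg_m|+C_j|m|^{1/2}\sum_{i<j}E_{m,i}.
\]
Each factor $|m|^{1/2}$ comes with one fewer $s$ derivative. Time derivatives follow from \eqref{eq:modes}, and each costs at most a factor $|m|$. Hence $\sum_{m\ne0}\eta_me^{im\theta}\in S^{\nu+1}$ and $\sum_{m\ne0}\psi_me^{im\theta}\in S^\nu$, with finite loss.

\emph{Step 2. The mean mode.} Consider
\[
\partial_t\eta_0=g_0+\mu,\qquad\partial_t\psi_0=\beta\eta_0,\qquad(\log a+KJ)\mu=\psi_0.
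\]
By \eqref{eq:KJ}, $\|\mu\|_\infty\le CL^{-1}\|\psi_0\|_\infty$. For small $t_0$ the equation $\psi_0=\int_0^t\beta\int_0^{t'}(g_0+\mu)$ is therefore solved by contraction in each norm $\sup t^{-\nu'}\|\psi_0\|_\infty$ with $\nu'\ge1/8$. The $s$ derivatives solve the same equation, with commutator terms controlled by \eqref{eq:KJ} and induction. Time derivatives follow from the system. Thus $\mu,\psi_0\in S^\nu$ and $\eta_0\in S^{\nu+1}$. Also $K(1-J)\mu\in S^{\nu+1/2}$, at the cost of a number of derivatives that depends only on $\delta$.

\emph{Step 3. Extension to the fluid.} Let $\eta=\sum_m\eta_me^{im\theta}$. Let $\chi_+$ be a cutoff supported outside the tube and equal to one near $\partial\Omega_*$. Define
\begin{gather*}
\varphi_2=\G\mu+\chi\sum_{m\ne0}\psi_m(a/r)^{|m|}e^{im\theta},\qquad\varphi=\varphi_1+\varphi_2,\\
W=\chi\frac\eta re_r+\chi_+\int_0^t(g+\nabla\varphi_2)\,dt',\qquad B_1=g+\nabla\varphi_2-DW+W\cdot\nabla V.
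\end{gather*}
Then $\varphi\in S^\nu$, $W\in S^{\nu+1/2}$ and $B_1\in S^{\nu-1/2}$. The sum in $\varphi_2$ belongs to $r^{-1}S^{\nu+1/2}$ and is harmonic in each normal plane. The difference between $\Delta$ and the Laplacian of the normal plane maps $r^jS^{\nu'}$ to $r^{j-1}S^{\nu'}$. Hence $r^2\Delta\varphi_2\in S^{\nu+1/2}$.

On $\partial_+M$ the functions $\varphi_2$, $V$ and $B_1$ vanish. On $\partial_-M$ we have the exact identities
\[
DW-W\cdot\nabla V=a^{-1}\eta_te_r,\qquad W\cdot DV=-\beta\eta.
\]
By \eqref{eq:green} we also have there, modulo $S^{\nu+1/2}$,
\[
\varphi_2\equiv\sum_m\psi_me^{im\theta},\qquad r\partial_r\varphi_2\equiv\mu-\sum_m|m|\psi_me^{im\theta}.
\]
The mode equations now give $D\varphi_2+W\cdot DV\in S^{\nu-1/2}$ and $B_1\cdot e_r\in S^\nu$ on $\partial_-M$. Since $\nabla a\in S^{1/2}$, the trace $b_1$ of $B_1\cdot\nabla(r-a)$ on $\partial_-M$ belongs to $S^\nu$. The field $B=B_1-\chi b_1e_r$ is tangent to $\partial U_t$, and $\mathcal L(\varphi,W,B)-f\in S^{\nu+1/2}$.
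\end{proof}

\section{Construction of an approximate solution}\label{sec:approx}

By \eqref{eq:meridian}, we may subtract an exact form from $\alpha$ and assume that
\begin{equation}\label{eq:gauge}
\alpha(\partial_\theta)=0\quad\text{on }\partial_-M.
\end{equation}

\subsection{Transport of the circulation}

\begin{lemma}\label{lem:transport}
Fix a collar $\mathcal C$ of $\partial_-M$. Let $B\in S^{-1/4}$ be tangent to the boundary, and let $t_0$ be small in terms of a seminorm of $B$ of fixed order. There are diffeomorphisms $\Psi(t)$ of $M$, with $\partial_t\Psi=B\circ\Psi$, which tend to the identity on $\partial_-M$ and outside $\mathcal C$ as $t\downarrow0$, and which have the following properties.

The field $z$ on $U_t$ defined by $(X_0\circ\Psi)^*z^\flat=\alpha$ satisfies $|\curl z|\le C/r$ and has a bounded limit $z_*$ as $t\downarrow0$. If $\phi_*\in H_0^1(\Omega_*)$ solves $\Delta\phi_*=-\dv z_*$, then, with finite loss,
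\begin{equation}\label{eq:z}
z,\ z_*,\ \nabla\phi_*\in S^0,\qquad z-z_*\in r^{-1}S^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $f=O_Z(w)$ if every $\|f/w\|_k$ is bounded, with finite loss in terms of $B$. Considering $\xi\le t$ and $\xi\ge t$ separately shows that, for $j=0,1$,
\begin{equation}\label{eq:divide}
f=O_Z(t^{-c}\varrho^j)\quad\Longrightarrow\quad(f-f|_{\xi=0})/\xi=O_Z(t^{-c}\varrho^{j-2}).
\end{equation}
The coordinate components of $B$ satisfy $B^\xi=O_Z(t^{-1/3}\varrho)$ and $B^\xi|_{\xi=0}=0$, and therefore
\[
B^\xi/\xi=O_Z(t^{-5/6}),\qquad B^\theta=O_Z(t^{-5/6}),\qquad B^s=O_Z(t^{-1/3}).
\]
In particular, $\xi$ changes along a trajectory by a factor close to one.

\emph{Step 1. The labels.} Take a cutoff $\chi_1(\xi)$, equal to one near zero and supported well inside $\mathcal C$. The field
\[
B^0=(1-\chi_1)B+\chi_1B|_{\xi=0}
\]
is $O(t^{-5/6})$ in every $C^k(M)$. It has a flow $\Psi^0$ with $\Psi^0(0)=\id$, bounded in every $C^k(M)$ together with its inverse. Let $\Psi$ be the flow of $B$ with $\Psi(t_0)=\Psi^0(t_0)$. Then $\Psi=\Psi^0$ on $\partial_-M$ and outside $\mathcal C$. Away from $\partial_-M$, the usual estimates for flows bound all $Z$ derivatives of $\Psi^{\pm1}$.

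Near $\partial_-M$ write
\[
\Psi^{-1}=\big(\xi e^{\lambda_1},\ \theta+\lambda_2,\ s+\lambda_0(t,\theta,s)+\xi\lambda_3\big).
\]
The boundary flow starts from the identity, so $\lambda_0=O_Z(t^{2/3})$. The components of $\Psi^{-1}$ are transported by $B$. Together with \eqref{eq:divide}, this gives
\begin{gather*}
(\partial_t+B)\lambda_1=-B^\xi/\xi,\qquad(\partial_t+B)\lambda_2=-B^\theta,\\
(\partial_t+B+B^\xi/\xi)\lambda_3=-\xi^{-1}(B-B|_{\xi=0})(s+\lambda_0)=O_Z(t^{-1/3}\varrho^{-2}).
\end{gather*}
At $t=t_0$ we have $\lambda_1=\lambda_3=0$, and $\lambda_2$ is independent of $\xi$ and bounded in every $C^k$.

Take $(\lambda,j)=(\lambda_1,0)$, $(\lambda_2,0)$ or $(\lambda_3,1)$. Along each trajectory the quantities $\lambda_{l,I}=\varrho^{2l+j}\partial_\xi^l\partial_{\theta,s}^I\lambda$, $l+|I|\le k$, obey
\[
\frac d{dt}\lambda_{l,I}=\frac{2l+j}{2\varrho^2}\lambda_{l,I}+O(t^{-5/6})\Big(1+\sum_{l'+|I'|\le k}|\lambda_{l',I'}|\Big).
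\]
The first term is a damping term when we integrate downwards from $t_0$. Gronwall's inequality bounds the spatial derivatives, and the equations then bound the time derivatives. Thus
\begin{equation}\label{eq:lambda}
\lambda_1,\lambda_2=O_Z(1),\qquad\lambda_0+\xi\lambda_3=O_Z(\varrho).
\end{equation}

\emph{Step 2. The transported form.} Use the frame $(E_1,E_2,E_3)=(\varrho\partial_\xi,\varrho^{-1}\partial_\theta,\partial_s)$. By \eqref{eq:gauge}, $\alpha(\partial_\theta)$ is a smooth multiple of $\xi$. Hence \eqref{eq:lambda} shows that $\Psi_*\alpha$ has components $O_Z(1)$ in this frame. Its exterior derivative has components $O(1/\varrho)$. On $U_t$, near the wall,
\[
\partial_r=2(r/\varrho)E_1,\qquad r^{-1}\partial_\theta=(\varrho/r)E_2,\qquad\partial_s=E_3-(2aa_s/\varrho)E_1,\qquad r\le\varrho.
\]
It follows that $z\in S^0$ and $|\curl z|\le C/r$. Since $z^\flat$ is transported by $V+B\in S^{-1/2}$,
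\[
\partial_tz=-(V+B)\cdot\nabla z-\big(\nabla(V+B)\big)^{\mathsf T}z\in r^{-1}S^{-1/2}.
\]
Integration at fixed $x$ gives the limit $z_*$ and the bound for $z-z_*$. Letting $t\downarrow0$ in the frame bounds shows that all derivatives of $z_*$ under $r\partial_r,\partial_\theta,\partial_s$ are bounded.

\emph{Step 3. The terminal potential.} The field $\mathsf T=\chi(r^2)\partial_s$ is smooth across $\gamma$, and each $\mathsf T^jz_*$ is bounded. The $L^p$ estimate for equations in divergence form, applied to difference quotients along $\mathsf T$, gives $\mathsf T^j\phi_*\in W^{1,p}(\Omega_*)$ for all $j$ and all $p<\infty$. Interior estimates on balls of radius $r/2$, with induction on $j$, give $|(r\nabla)^l\nabla\mathsf T^j\phi_*|\le Cr^{-3/p}$ near $\gamma$. Elsewhere ordinary elliptic regularity applies. Since $p$ is arbitrary, $\nabla\phi_*\in S^0$.
\end{proof}

\subsection{The nonlinear system}

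Given $f$, let $(\varphi,W,B)=\mathcal Rf$, and take $\Psi,z,z_*,\phi_*$ from Lemma~\ref{lem:transport}. The fluid domain will be $(\id+W)(U_t)$. On $U_t$ define
\begin{equation}\label{eq:ansatz}
\begin{gathered}
F=I+\nabla W,\qquad\phi=\G q+\phi_*+\varphi+V\cdot W,\\
u=F^{-\mathsf T}(z+\nabla\phi),\qquad u_T=z_*+\nabla\phi_*.
\end{gathered}
\end{equation}
Let $\mathcal H$ be the mean curvature of $(\id+W)(\partial U_t)$. The errors in incompressibility, particle transport and Bernoulli's law are measured by
\begin{align*}
\mathcal F_1&=\dv\big((\det F)F^{-1}u\big),\\
\mathcal F_2&=V+DW+FB-u,\\
\mathcal F_3&=\big((D+B\cdot\nabla)\phi-\tfrac12|u|^2+\sigma\mathcal H-V\cdot\mathcal F_2\big)\big|_{\partial M}.
\end{align*}
Put $\mathcal N(f)=f-(r^2\mathcal F_1,\,t^{1/2}\mathcal F_2,\,t\mathcal F_3)$.

\begin{lemma}\label{lem:gain}
There is an integer $d$ such that the following holds for all small $t_0$. If $f\in S^{1/4}$ and $\|t^{-1/4}f\|_d\le1$, then $\mathcal N(f)$ is defined and belongs to $S^{1/2}$, with loss at most $d$.
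\end{lemma}

\begin{proof}
We have $\varphi\in S^{1/4}$, $W\in S^{3/4}$, $B\in S^{-1/4}$ and $\nabla W\in r^{-1}S^{3/4}\subset S^{1/4}$. For small $t_0$, the bound on $f$ gives $|\nabla W|\le1/2$ and allows the use of Lemma~\ref{lem:transport}.

Expand $F^{-\mathsf T}=I-(\nabla W)^{\mathsf T}+S^{1/2}$. The two terms $(\nabla W)^{\mathsf T}V$ in $u$ cancel. By \eqref{eq:rules}, \eqref{eq:V} and \eqref{eq:z} we obtain, modulo $r^{-1}S^{1/2}$,
\begin{align}
u&\equiv u_T+\nabla\G q+\nabla\varphi+W\cdot\nabla V,\label{eq:u}\\
(\det F)F^{-1}u&\equiv u+V\dv W-V\cdot\nabla W\equiv u_T+\nabla\G q+\nabla\varphi+\curl(V\times W).\notag
\end{align}
The field $u_T+\nabla\G q$ is divergence free and differs from $V$ by an element of $S^0$. Also $B\cdot\nabla W\in S^0$. Hence
\[
\mathcal F_1-\Delta\varphi\in r^{-2}S^{1/2},\qquad\mathcal F_2-(DW-W\cdot\nabla V+B-\nabla\varphi)\in S^0.
\]

For $\mathcal F_3$ we compute modulo $S^{-1/2}$. The terms $\mathcal H$ and $D\phi_*=V\cdot\nabla\phi_*$ belong to this class. Since $\nabla\phi-V$ and $u-V$ belong to $S^{-1/4}$,
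\[
B\cdot\nabla\phi\equiv B\cdot V,\qquad\tfrac12|u|^2\equiv\tfrac12|V|^2+V\cdot(\nabla\varphi+W\cdot\nabla V).
\]
Therefore
\[
\mathcal F_3\equiv D\varphi+W\cdot DV+\big(D\G q-\tfrac12|V|^2\big).
\]
The bracket vanishes on $\partial_+M$. On $\partial_-M$ it belongs to $S^{-1/2}$ by \eqref{eq:green} and \eqref{eq:bern0}. Thus $\mathcal N(f)$ differs from $f-\mathcal L\mathcal Rf$ by an element of $S^{1/2}$, and Proposition~\ref{prop:inverse} concludes the proof. Only finitely many operations were used, each with finite loss.
\end{proof}

Call a smooth function on $(0,t_0]\times M$ \emph{flat} if each of its derivatives is $O(t^N)$ for every $N$. Call it \emph{tempered} if each derivative is $O(t^{-N})$ for some $N$.

\begin{proposition}\label{prop:approx}
For small $t_0$ there is $f\in S^{1/2}$ for which $\mathcal F_1,\mathcal F_2,\mathcal F_3$ are flat. For this $f$,
\begin{equation}\label{eq:final}
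W\in S^1,\qquad B\in S^0,\qquad u-u_T-\nabla\G q\in r^{-1}S^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Smoothing.} Use the coordinates $(L,\log(1+\xi/t),\theta,s)$ in the tube and $(L,x)$ away from $\partial_-M$. They cover $(0,t_0]\times M$ by boxes of a fixed size, with bounded overlap and uniformly smooth transition maps. The norm $\|\cdot\|_k$ is equivalent to the supremum of the $C^k$ norms on the boxes.

Put $\delta'=1/(10(d+1))$. Apply a partition of unity, use Seeley's extension across the boundary faces, and cut off smoothly at frequency $t^{-\delta'}$, with $t$ frozen in each box. After multiplication by a slightly larger cutoff, sum the pieces. Do the same on $\partial M$. This defines a linear operator $\mathcal P$ such that, for all $\nu,k,n$,
\begin{equation}\label{eq:smoothing}
\|t^{-\nu}\mathcal Pg\|_{k+n}\le C\|t^{-\nu-n\delta'}g\|_k,\qquad\|t^{-\nu-n\delta'}(g-\mathcal Pg)\|_k\le C\|t^{-\nu}g\|_{k+n},
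\end{equation}
with constants independent of $t_0$.

\emph{Step 2. The fixed point.} Lemma~\ref{lem:gain} bounds $\|t^{-2/5}\mathcal N(f)\|_k$. By \eqref{eq:smoothing},
\[
\|t^{-1/4}\mathcal P\mathcal N(f)\|_{k+d+1}\le t_0^{1/20}A_k\big(\|t^{-1/4}f\|_{k+d}\big),\qquad k\ge0,
\]
with nondecreasing functions $A_k$ independent of $t_0$. Set $c_0=1$ and $c_{k+1}=A_k(c_k)$, and choose $t_0<1$ so small that $t_0^{1/20}c_1\le1$. Then $\mathcal P\mathcal N$ preserves
\[
\mathcal K=\{f:\ \|t^{-1/4}f\|_{k+d}\le c_k\text{ for all }k\ge0\}.
\]
This set is convex and compact for $C^\infty$ convergence on compact time intervals.

Convergence in $\mathcal K$ implies convergence in every seminorm of $S^{1/4}$, and hence convergence of $\mathcal Rf$. The flows then converge by continuous dependence. The fields $z_*$ converge boundedly and locally smoothly off $\gamma$, so the potentials $\phi_*$ converge locally smoothly off $\gamma$. Thus $\mathcal P\mathcal N$ is continuous on $\mathcal K$, and the Schauder--Tychonoff theorem gives $f=\mathcal P\mathcal N(f)$.

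Since $\mathcal N(f)\in S^{1/2}$, \eqref{eq:smoothing} shows that $f\in S^{1/2}$ and that $f-\mathcal N(f)=(\mathcal P-1)\mathcal N(f)$ is flat. Proposition~\ref{prop:inverse} with $\nu=1/2$ and \eqref{eq:u} give \eqref{eq:final}.
\end{proof}

\section{Nonlinear energy estimates}\label{sec:energy}

In this section $M$ is identified with a smooth compact connected domain in $\R^3$, with coordinates $y$. Time derivatives are taken at fixed $y$, while $\nabla$ refers to the physical variable. For a family of embeddings $X$ with velocity $v$, define on the boundary
\[
\mathfrak b=X_{tt}\cdot n-\sigma|\II|^2,\qquad\mathfrak c=n\cdot(\nabla v)n,
\]
where $\II$ is the second fundamental form. For a solution, $X_{tt}\cdot n$ is the Taylor coefficient $-\partial_np$.

\begin{theorem}\label{thm:stability}
Let $\alpha$ be a smooth one-form on $M$. Let $\bar X$ and $\bar\phi$ be tempered, with $\bar X(t)$ orientation preserving. Assume that
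\begin{equation}\label{eq:H1}
\bar X_t\cdot d\bar X-\alpha-d\bar\phi,\qquad\partial_t\det\partial_y\bar X,\qquad\big(\bar\phi_t-\tfrac12|\bar X_t|^2+\sigma\bar{\mathcal H}\big)\big|_{\partial M}
\end{equation}
are flat. Assume also that, for some $C_0$, the family $X=\bar X$ satisfies
\begin{equation}\label{eq:H2}
\begin{gathered}
|X(t,y)-X(t,y')|\ge C_0^{-1}t^{C_0}|y-y'|,\qquad|\nabla v|\le C_0/t,\\
\mathfrak b\ge C_0^{-1},\qquad|\partial_t\mathfrak b|\le C_0\mathfrak b/t,\qquad\sigma|\nabla_\Gamma\mathfrak c|^2\le C_0\mathfrak b/t^2.
\end{gathered}
\end{equation}
Then on some interval $(0,t_1]$ there is a smooth solution $X$ which carries $\alpha$ and for which $X-\bar X$ is flat.
\end{theorem}

\subsection{Solutions starting at a positive time}

Put $\bar p=\frac12|\bar X_t|^2-\bar\phi_t$. For small $\varepsilon>0$ prescribe $X(\varepsilon)=\bar X(\varepsilon)$ and $X_t\cdot dX=\alpha+d\bar\phi+d\vartheta$ at $t=\varepsilon$. Here $\vartheta$ vanishes on the boundary and makes the velocity divergence free. Elliptic estimates on $\bar X(\varepsilon)(M)$ hold with constants that are powers of $1/\varepsilon$. Hence $\vartheta=O(\varepsilon^N)$ in every $C^k$, for every $N$.

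The same is true of $p-\bar p$, because $\bar p$ satisfies the pressure problem
\[
-\Delta p=\operatorname{tr}(\nabla v)^2,\qquad p|_{\partial\Omega_t}=\sigma\mathcal H
\]
up to flat errors. In particular, the Taylor condition holds if $\sigma=0$. The local theory gives a smooth solution on an interval $[\varepsilon,t_2]$. With $\mathsf m=\det\partial_y\bar X(\varepsilon)$, it satisfies
\begin{equation}\label{eq:lag}
X_{tt}\cdot dX+dp=0,\qquad\det\partial_yX=\mathsf m,\qquad(p-\sigma\mathcal H)|_{\partial M}=0,
\end{equation}
and the Cauchy invariance
\begin{equation}\label{eq:cauchy}
dX_t^i\wedge dX^i=d\alpha.
\end{equation}
The pair $(\bar X,\bar p)$ satisfies these equations with errors that are flat for $t\ge\varepsilon$, uniformly in $\varepsilon$. Set $w=X-\bar X$ and $P=p-\bar p$. Differentiating the pressure problem repeatedly in time shows that every derivative of $w$ at $t=\varepsilon$ is $O(\varepsilon^N)$ for all $N$.

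Constants below are independent of $\varepsilon$ and $t_2$. Let $\mathsf P(\ell,N)$ denote the bound
\[
|\partial_t^i\partial_y^Iw|\le Ct^N\quad\text{on }[\varepsilon,t_2]\times M,\qquad i\le\ell+1,\quad|I|\le20.
\]
We write $A\lesssim B$ if $A\le Ct^{-\kappa}B$. The exponent $\kappa$ may depend on the number of derivatives and change from line to line, but it does not depend on $N$. In the next two lemmas we assume that $X$ satisfies \eqref{eq:H2} with a fixed constant.

\subsection{Time derivatives}

\begin{lemma}\label{lem:time}
Let $N$ be sufficiently large in terms of $k$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $\ell\ge200$, $k=\lfloor3\ell/2\rfloor$ and $\mathsf P(\ell,N)$ holds, then $\|\partial_t^iw\|_{L^2}\lesssim t^N$ for $i\le k$.
\item If $\mathsf P(k+5,N)$ holds, then $\|\partial_t^iw\|_{L^2}\lesssim t^{2N}$ for $i\le k$.
\end{enumerate}
\end{lemma}

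\begin{proof}
\emph{Step 1. The linearization.} Put
\[
\zeta=(\partial_yX)^{-1}w,\quad\pi=P+X_{tt}\cdot w,\quad g=(\partial_yX)^{\mathsf T}\partial_yX,\quad b=(\partial_yX)^{\mathsf T}\partial_yX_t,\quad h=n\cdot(\partial_yX)\zeta.
\]
The linearizations of the three equations \eqref{eq:lag} at $(X,p)$, applied to an arbitrary pair $(w,P)$, are
\begin{equation}\label{eq:lin}
g\zeta_{tt}+2b\zeta_t+\nabla_y\pi,\qquad\dv_y(\mathsf m\zeta),\qquad\pi-(\mathfrak b-\sigma\Delta_\Gamma)h.
\end{equation}
The first formula uses the symmetry of $(\partial_yX)^{\mathsf T}\partial_yX_{tt}$. The last uses the variation $-\Delta_\Gamma h-|\II|^2h+w\cdot\nabla_\Gamma\mathcal H$ of $\mathcal H$, and the fact that the tangential part of $X_{tt}$ is $-\sigma\nabla_\Gamma\mathcal H$.

We have $h\,dS=\mathsf m\,\zeta\cdot n_M\,dS_y$, where $n_M$ is the normal of $M$. Define the symmetric form
\[
Q(\zeta,\zeta')=\int_{\partial\Omega_t}\big(\mathfrak b\,hh'+\sigma\nabla_\Gamma h\cdot\nabla_\Gamma h'\big)dS.
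\]
A superscript $(i)$ denotes the $i$th time derivative of $g$, $b$ or $Q$, with the arguments held fixed. For fixed $\zeta$ we have $\partial_tdS=-\mathfrak c\,dS$ and $\partial_th=\mathfrak ch$. Thus \eqref{eq:H2} gives
\begin{equation}\label{eq:relative}
|g^{(1)}(\zeta,\zeta)|\le\frac Ctg(\zeta,\zeta),\qquad|Q^{(1)}(\zeta,\zeta)|\le\frac CtQ(\zeta,\zeta).
\end{equation}
The last condition in \eqref{eq:H2} controls the term $2\sigma h\nabla_\Gamma\mathfrak c\cdot\nabla_\Gamma h$. Note also that $g^{(1)}=b+b^{\mathsf T}$.

\emph{Step 2. The differentiated system.} In case (a) put $\varsigma=t^N$. In case (b) put $\varsigma=t^{2N}$ and $\ell=0$. Define $\zeta_j$ and $\pi_j$ by expanding $\partial_t^j\zeta$ and $\partial_t^j\pi$ with Leibniz' rule and deleting the terms in which $w$ has fewer than $\ell$ time derivatives. Thus
\begin{equation}\label{eq:zetaj}
\zeta_j=\sum_{i=\ell}^j\binom ji\big(\partial_t^{j-i}(\partial_yX)^{-1}\big)\partial_t^iw.
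\end{equation}
Let $R$ denote any function such that $R$ and $\partial_tR$ are $\lesssim\varsigma$ in $C^{10}$. Pascal's rule gives $\partial_t\zeta_j=\zeta_{j+1}+R$, because the difference involves only $\partial_t^\ell w$ and is zero when $\ell=0$.

Apply $\partial_t^j$, $j\le k+2$, to one of the equations \eqref{eq:lag}. The pressure enters linearly with constant coefficients. In case (a), since $k+4<2\ell$, the remaining expression has the form
\[
A(X)+\sum_{i\ge\ell}A_i(X)\partial_t^iX.
\]
The $A_i$ are spatial differential operators of order at most two, and $A,A_i$ involve fewer than $\ell$ time derivatives of $X$. Subtracting the same expression for $\bar X$ leaves $\sum_{i\ge\ell}A_i(X)\partial_t^iw+R$. This sum is the $j$th derivative of the linearization with the same terms deleted as above. In case (b), the difference equals the $j$th derivative of the full linearization plus quadratic terms, which are of type $R$.

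In both cases, therefore, the differentiated expressions \eqref{eq:lin}, written in terms of $\zeta_j$ and $\pi_j$, are of type $R$. In case (a) their coefficients involve at most $k-\ell+5\le\ell$ time derivatives of $X$, because $\zeta_i=0$ for $i<\ell$. So in both cases all coefficients that occur are $\lesssim1$.

Subtract $\mathsf m^{-1}\nabla_y\Delta_y^{-1}\dv_y(\mathsf m\zeta_j)$ from $\zeta_j$, using the Dirichlet Laplacian of the fixed domain $M$. This correction and its time derivative are $\lesssim\varsigma$ in $H^{10}$. Extend the error in the boundary equation into $M$ and absorb it in $\pi_j$. Keeping the same names, we obtain for $j\le k$
\begin{gather}
\sum_{i\le j}\binom ji\big(g^{(j-i)}\zeta_{i+2}+2b^{(j-i)}\zeta_{i+1}\big)+\nabla_y\pi_j=R',\label{eq:mom}\\
\int_{\partial M}\pi_j\,\mathsf m\,\zeta'\cdot n_M\,dS_y=\sum_{i\le j}\binom jiQ^{(j-i)}(\zeta_i,\zeta')\quad\text{for all }\zeta'.\label{eq:bdry}
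\end{gather}
Moreover, $\dv_y(\mathsf m\zeta_j)=0$ and $\partial_t\zeta_j=\zeta_{j+1}+R'$ for $j\le k+1$. Here $R'$ denotes terms with $\|R'\|_{H^2}\lesssim\varsigma$.

\emph{Step 3. The energy.} Set
\[
E_j=\int_M\mathsf m\,g(\zeta_{j+1},\zeta_{j+1})\,dy+Q(\zeta_j,\zeta_j),\qquad I_j=2\sum_{i<j}\binom jiQ^{(j-i)}(\zeta_i,\zeta_j).
\]
Up to powers of $t$, $Q(\zeta,\zeta)^{1/2}$ is equivalent to the norm of $\zeta\cdot n_M$ in $L^2(\partial M)$ if $\sigma=0$, and in $H^1(\partial M)$ if $\sigma>0$. Hence the forms that occur satisfy $|Q^{(i)}(\zeta,\zeta')|^2\lesssim Q(\zeta,\zeta)Q(\zeta',\zeta')$.

Assume inductively that $E_i\lesssim\varsigma^2$ for $i<j$. Multiply \eqref{eq:mom} by $2\mathsf m\zeta_{j+1}$, integrate, and use \eqref{eq:bdry}. The terms $Q^{(j-i)}(\zeta_i,\zeta_{j+1})$ with $i<j$ cancel against $\partial_tI_j$. What remains is
\[
\frac d{dt}(E_j+I_j)=(2j+1)\Big(Q^{(1)}(\zeta_j,\zeta_j)-\int_M\mathsf m\,g^{(1)}(\zeta_{j+1},\zeta_{j+1})\,dy\Big)+\mathrm{Err}_j,
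\]
with $|I_j|+|\mathrm{Err}_j|\lesssim\varsigma E_j^{1/2}+\varsigma^2$. By \eqref{eq:relative} and Young's inequality,
\[
E_j\le2(E_j+I_j)+Ct^{-\kappa}\varsigma^2,\qquad\frac d{dt}(E_j+I_j)\le\frac{C_j}t(E_j+I_j)+Ct^{-\kappa}\varsigma^2.
\]
The constant $C_j$ depends only on $j$ and the constant in \eqref{eq:H2}. The initial values are smaller than every power of $\varepsilon$. If $2N>C_j+\kappa$, integration from $\varepsilon$ gives $E_j\lesssim\varsigma^2$.

This bounds $\zeta_1,\dots,\zeta_{k+1}$ in $L^2$, and $\zeta_0$ follows by integration in time. The triangular system \eqref{eq:zetaj} then bounds $\partial_t^iw$ for $\ell\le i\le k$.
\end{proof}

\subsection{Spatial derivatives}

\begin{lemma}\label{lem:space}
Under the assumptions of Lemma~\ref{lem:time}(a), with $N$ large in terms of $\ell$,
\begin{equation}\label{eq:space}
\|\partial_t^jw\|_{H^m}\lesssim t^N\qquad\text{whenever }j+2m\le k.
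\end{equation}
\end{lemma}

\begin{proof}
The case $m=0$ is Lemma~\ref{lem:time}(a). We prove \eqref{eq:space} for the pair $(j,m+1)$, assuming it for $(i,m)$ with $i\le j+2$ and for $(i,m+1)$ with $i<j$. The case $j=m=0$ is contained in $\mathsf P(\ell,N)$.

Choose vector fields $T_0,T_1,\dots,T_p$ that span the tangent space everywhere on $M$. Choose them so that $T_1,\dots,T_p$ are tangent to $\partial M$ and span at least a plane at every point. Let $T^I$ be a product of $m$ of these fields, and regard $f=\partial_t^jT^Iw$ as a vector field on $\Omega_t$. We must show that $\|\nabla f\|_{L^2(\Omega_t)}\lesssim t^N$. We use a further induction on the number of factors $T_0$.

\emph{Step 1. The equations for $f$.} Apply $\partial_t^j$ and the Lie derivatives along $T^I$ to \eqref{eq:lag} and \eqref{eq:cauchy}, and subtract the equations for $\bar X$. The boundary condition is used only when $T_0$ does not occur. We obtain the linearizations at $X$ applied to $(f,\partial_t^jT^IP)$, flat terms, and products in which no factor involving $w$ has received all the derivatives $\partial_t^jT^I$. Each product contains a factor involving $w$.

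In each product all factors but one are controlled in $C^2$. For $m\le16$ this follows from $\mathsf P(\ell,N)$, since at most one factor has more than $\ell$ time derivatives. For $m>16$, at most one factor receives more than $m/2$ of the fields $T_i$, and we use the induction hypothesis and $H^m\subset C^{\lfloor m/2\rfloor+4}$. The remaining factor is bounded in $L^2(M)$ by the induction hypothesis, with one exception in \eqref{eq:cauchy} that is displayed below. In the curvature term it consists of at most two tangential derivatives of a function already bounded in $H^1(M)$, so it is bounded in $H^{-3/2}(\partial M)$.

With $\Pi=\partial_t^jT^IP+X_{tt}\cdot f$, we conclude that
\begin{gather}
\|\dv f\|_{L^2}+\|\nabla\Pi\|_{L^2}\lesssim t^N,\label{eq:div}\\
\big\|\partial_t(df^i\wedge dX^i)-(2-j)\,df^i\wedge dX_t^i\big\|_{L^2}\lesssim t^N.\label{eq:curlform}
\end{gather}
If $T_0$ does not occur, then also
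\begin{equation}\label{eq:trace}
(\mathfrak b-\sigma\Delta_\Gamma)(f\cdot n)=\Pi+\sigma R''+\text{flat},\qquad\|R''\|_{H^{-3/2}(\partial M)}\lesssim t^N.
\end{equation}
The two-form $df^i\wedge dX^i$ represents $\curl f$. Since $|\nabla v|\le C/t$, \eqref{eq:curlform} gives
\begin{equation}\label{eq:curl}
\frac d{dt}\|\curl f\|_{L^2(\Omega_t)}\le\frac{C_j}t\|\nabla f\|_{L^2(\Omega_t)}+Ct^{N-\kappa}.
\end{equation}

\emph{Step 2. The div--curl estimate.} We claim that
\begin{equation}\label{eq:divcurl}
\|\nabla f\|_{L^2(\Omega_t)}\le2\|\curl f\|_{L^2(\Omega_t)}+Ct^{N-\kappa}.
\end{equation}
Suppose first that $T_0$ does not occur. Integrating \eqref{eq:trace} over the boundary bounds the boundary mean of $\Pi$. Then \eqref{eq:div} gives $\|\Pi\|_{H^1}\lesssim t^N+\|f\|_{L^2(\partial\Omega_t)}$. In \eqref{eq:trace}, divide by $\mathfrak b$ if $\sigma=0$, and use the ellipticity of $\Delta_\Gamma$ if $\sigma>0$. In either case,
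\[
\|f\cdot n\|_{H^{1/2}(\partial\Omega_t)}\lesssim t^N+\|f\|_{L^2(\partial\Omega_t)}.
\]
The trace inequality gives $\|f\|^2_{L^2(\partial\Omega_t)}\lesssim t^N\|f\|_{H^1}$. With $f^\top$ the tangential part of $f$, integration by parts gives
\[
\int_{\Omega_t}\big(|\nabla f|^2-|\curl f|^2-|\dv f|^2\big)dx=\int_{\partial\Omega_t}\big(2f^\top\cdot\nabla_\Gamma(f\cdot n)-\II(f^\top,f^\top)-\mathcal H(f\cdot n)^2\big)dS.
\]
The right side is $\lesssim t^N\|f\|_{H^1}+t^{N/2}\|f\|_{H^1}^{3/2}$, and Young's inequality proves \eqref{eq:divcurl}.

If $T_0$ occurs, then for $i\ge1$ the function $T_if$ equals $T_0\partial_t^jT^{I'}w$ up to lower order terms, where $T^{I'}$ has one fewer factor $T_0$. Thus $\|T_if\|_{L^2}\lesssim t^N$ by induction. At every point this controls $\nabla f$ on a plane. A gradient matrix vanishing on a plane has rank at most one, and for such a matrix $|\nabla f|^2=|\curl f|^2+|\dv f|^2$. This proves \eqref{eq:divcurl} again.

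Insert \eqref{eq:divcurl} in \eqref{eq:curl} and integrate from $\varepsilon$. For large $N$ we get $\|\curl f\|_{L^2}\lesssim t^N$, and \eqref{eq:divcurl} completes the induction.
\end{proof}

\subsection{A common interval of existence}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Suppose that $\mathsf P(200,N)$ holds and that $X$ satisfies \eqref{eq:H2} with $2C_0$ in place of $C_0$. Lemma~\ref{lem:space} gives $\|\partial_t^jw\|_{H^{30}}\lesssim t^N$ for $j\le240$, and hence $\mathsf P(206,N-\kappa)$. Lemma~\ref{lem:time}(b) gives $\|\partial_t^jw\|_{L^2}\lesssim t^{2N}$ for $j\le201$. By interpolation,
\[
\|\partial_t^jw\|_{C^{20}}\le C\|\partial_t^jw\|_{H^{22}}\lesssim t^{19N/15},\qquad j\le201.
\]
There is therefore $N_0$ such that
\begin{equation}\label{eq:improve}
\mathsf P(200,N)\quad\Longrightarrow\quad\mathsf P(200,N+1)\qquad\text{for all }N\ge N_0.
\end{equation}

Enlarge $N_0$ so that, for small times, $\mathsf P(200,N_0)$ with constant one implies \eqref{eq:H2} for $X$ with constant $2C_0$. Take this bound as a bootstrap assumption. It holds strictly at $t=\varepsilon$. By \eqref{eq:improve} it improves to constant $1/2$ for $t\le t_1$, where $t_1$ is independent of $\varepsilon$. So it holds as long as the solution exists in $[\varepsilon,t_1]$.

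Iterating \eqref{eq:improve} gives $\mathsf P(200,N)$ for all $N$. If $\mathsf P(\ell,N)$ holds for all $N$, then Lemma~\ref{lem:space} with $m=22$ gives $\mathsf P(\ell+1,N)$ for all $N$. Thus \eqref{eq:space} holds for all $j,m,N$, and $w$ is flat, uniformly in $\varepsilon$.

At the end of any interval of existence within $[\varepsilon,t_1]$, the solution has a smooth embedded limit, which satisfies the Taylor condition if $\sigma=0$. The local theory continues it, so it exists on $[\varepsilon,t_1]$. By the Arzel\`a--Ascoli theorem, a subsequence converges smoothly on compact subintervals of $(0,t_1]$ as $\varepsilon\downarrow0$. The equations, the circulations and the bounds on $w$ pass to the limit.
\end{proof}

\section{The singular limit and the obstructions}\label{sec:proofs}

\subsection{Existence and asymptotics}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We construct an expanding cavity on $(0,T]$. Replacing $t$ by $T-t$ at the end changes the signs of $\alpha$ and $u_T$, and the hypotheses are invariant under this change.

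\emph{Step 1. The approximate solution.} Take the fields of Proposition~\ref{prop:approx} and set
\[
\Phi=X_0\circ\Psi,\qquad\bar X=(\id+W)\circ\Phi,\qquad\bar\phi=\phi\circ\Phi.
\]
The map $\Phi$ is a flow of the tempered field $V+B$. Since $|\nabla V|\le Cq/a^2\le C/t$ and $\nabla B\in S^{-1/2}$, Gronwall's inequality from $t_0$ shows that $\Phi$ and $\Phi^{-1}$ have tempered derivatives. Any two points of $U_t$ are joined in $U_t$ by a path of length at most $C$ times their distance, and $\nabla W\to0$ uniformly. Hence the first bound in \eqref{eq:H2} holds for small $t$.

By construction,
\[
\bar X_t=(u+\mathcal F_2)\circ\Phi,\qquad(u\circ\Phi)\cdot d\bar X=\alpha+d\bar\phi,\qquad\bar\phi_t=\big((D+B\cdot\nabla)\phi\big)\circ\Phi.
\]
By Piola's identity, $\mathcal F_1/\det F$ is the physical divergence of $u$. The three expressions \eqref{eq:H1} are therefore flat.

\emph{Step 2. The Taylor coefficients.} By \eqref{eq:V} and \eqref{eq:final}, $u=V+S^0$ and $F=I+S^{1/2}$. This gives $|\nabla\bar v|\le C/t$. The material derivative is $D+B\cdot\nabla$, and $B\cdot\nabla$ maps $S^\nu$ to $S^{\nu-1/2}$. On the inner boundary $\bar n=-e_r+S^{1/2}$, $DV=a_{tt}e_r$ and $|\II|^2\in S^{-1}$. Thus
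\[
\mathfrak b=\beta a+S^{-1},\qquad\nabla_\Gamma\mathfrak c\in S^{-3/2}.
\]
By \eqref{eq:beta}, $\beta a\asymp t^{-3/2}L^{-1/4}$ and $|\partial_t(\beta a)|\le C\beta a/t$. The boundary conditions in \eqref{eq:H2} follow.

On the outer boundary $V=0$, and \eqref{eq:final} gives
\[
\mathfrak b=\partial_n\G q_t+S^{-1/2},\qquad\nabla_\Gamma\mathfrak c\in S^0.
\]
By Hopf's lemma, $-\partial_nG$ is bounded above and below by positive constants on $\partial\Omega_*\times\gamma$. By \eqref{eq:qbounds}, $q_t\asymp t^{-1}L^{-3/2}$ and $|q_{tt}|\le Ct^{-2}L^{-3/2}$. Hence $\mathfrak b\asymp t^{-1}L^{-3/2}$, and \eqref{eq:H2} holds here too. Theorem~\ref{thm:stability} gives a solution $X$ which carries $\alpha$, with $X-\bar X$ flat. Flat changes do not affect the estimates below.

\emph{Step 3. Geometry and vorticity.} On $\partial M$ the flow $\Psi$ starts from the identity. Since $B\in S^0$, on $\partial_-M$ it changes $\theta$ by an element of $S^{1/2}$ and $s$ by an element of $S^1$. Together with $W\in S^1$, this proves \eqref{eq:shape}. The outer boundary converges smoothly for the same reasons. Formula \eqref{eq:law} is \eqref{eq:beta} with $q_0=(2\mathcal E/\pi)^{1/2}$.

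The vorticity form is $X_*d\alpha$. Up to a flat error this is $(\id+W)_*dz^\flat$, so Lemma~\ref{lem:transport} gives the upper bound in (iii). On $\partial_-M$,
\[
|\omega\cdot n|\,|X_\theta\times X_s|=|d\alpha(\partial_\theta,\partial_s)|,
\]
and $|X_\theta\times X_s|=a(1+o(1))$ by \eqref{eq:shape}. This proves (iii).

\emph{Step 4. Energy.} By \eqref{eq:green} and \eqref{eq:qbounds}, $|\nabla\G q-V|\le CL^{-1/2}(1+|\log r|)$. Hence \eqref{eq:final} gives
\[
\|u-u_T-V\|_{L^2(U_t)}\to0.
\]
Since $q\to0$, we have $V\to0$ in $L^p$ for $p<2$. Also $u_T\in L^p$ for every $p<\infty$, so $V\cdot u_T\to0$ in $L^1$. For every smooth test function $\psi$,
\[
\frac12\int_{U_t}\psi|V|^2dx=\pi\int_\gamma\psi\,q^2\log\frac1a\,ds+o(1)\longrightarrow\frac\pi2\int_\gamma\psi\,q_0^2\,ds=\int_\gamma\psi\,\mathcal E\,ds.
\]
As $W\to0$ in $C^1$, a change of variables proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:terminal}]
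Near each component of $\gamma$ the closed form $u_*^\flat$ equals $c\,ds$ plus an exact form, where $c$ is a constant. Choose $\psi\in C_c^\infty(\Omega_*)$ such that $\alpha=u_*^\flat-d\psi$ equals $c\,ds$ near that component. Then $\alpha$ is smooth on $M$ and satisfies \eqref{eq:gauge}. In Lemma~\ref{lem:transport}, take the collar $\mathcal C$ inside the set where $\alpha=c\,ds$.

The limit $\Psi(0)$ is the identity outside $\mathcal C$. Hence $z_*^\flat=\alpha+c\,d\lambda$, where $\lambda$ is the real-valued displacement in $s$ under $\Psi(0)^{-1}$. This function vanishes outside $\mathcal C$, and it is Lipschitz on $\Omega_*$ by \eqref{eq:lambda}. Thus
\[
u_T-u_*=\nabla(\phi_*+c\lambda-\psi)
\]
is the gradient of a function in $H_0^1(\Omega_*)$. It is also divergence free, so it vanishes.
\end{proof}

\subsection{Necessary conditions}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
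Time now runs in the original direction.

(i) Let $g$ be a smooth function supported on one component of $\gamma$, and let $\vartheta=g(s)\,ds$, a closed form in the tube. Let $f_\epsilon$ equal one for $r\le\epsilon^2$, vanish for $r\ge\epsilon$, and be affine in $\log r$ in between. For $t$ near $T$ we have $f_\epsilon=1$ on $\Gamma_-(t)$ and $f_\epsilon=0$ on $\Gamma_+(t)$. Stokes' theorem for $f_\epsilon v^\flat\wedge\vartheta$ gives
\[
\Big|\int_{\Gamma_-(t)}v^\flat\wedge\vartheta\Big|\le C\|v\|_{L^2}\|\nabla f_\epsilon\|_{L^2}+C\|\omega\|_{L^p}\|f_\epsilon\|_{L^{p'}}.
\]
Energy conservation bounds $\|v\|_{L^2}$, so the right side tends to zero with $\epsilon$, uniformly in $t$.

The integral on the left equals $\pm\int_{\partial_-M}\alpha\wedge X^*\vartheta$. On $\partial_-M$ we have $X^*\vartheta=g\,ds+d\psi_t$, where $\psi_t=\int_s^{s(X)}g$ tends to zero uniformly. Integration by parts gives $\int\alpha\wedge d\psi_t=\int\psi_t\,d\alpha\to0$. Therefore
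\[
\int_\gamma g(s)\Big(\oint_{m_s}\alpha\Big)ds=0,
\]
and \eqref{eq:meridian} follows because $g$ is arbitrary.

(ii) The volume form $X(t)^*dx$ is independent of time. Let $\varpi$ be the smooth vector field on $M$ whose contraction with it is $d\alpha$. Then $X(t)$ maps $\varpi$ to $\omega(t)$. In the limit, $X_T$ maps $\varpi$ to $\curl u_*$ in the interior.

Suppose that $\varpi$ is transverse to $\partial_-M$ at some point. Then an open set of interior points reaches $\partial_-M$ in finite positive or negative time. Its image is an open subset of $\Omega_*$ covered by integral curves of $\curl u_*$ that meet $\gamma$. This is impossible, because the union of these curves is a $C^1$ image of a two-dimensional set and has measure zero.

So $\varpi$ is tangent to $\partial_-M$, and no interior integral curve reaches $\partial_-M$ in finite time. If $\curl u_*$ were not tangent to $\gamma$ at some point, an integral curve in $\Omega_*\setminus\gamma$ would reach that point in finite time. Its preimage would reach $X_T^{-1}(\gamma)=\partial_-M$, a contradiction.
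\end{proof}

\begin{thebibliography}{99}
\bibitem{Alinhac} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989), 173--230.
\bibitem{BW} J. Bourgain and W. Wang, Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity, \emph{Ann. Scuola Norm. Sup. Pisa} 25 (1997), 197--215.
\bibitem{Castro} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano, Finite time singularities for the free boundary incompressible Euler equations, \emph{Ann. of Math.} 178 (2013), 1061--1134.
\bibitem{CWW} R. M. Chen, S. Walsh and M. H. Wheeler, Finite-time self-similar implosion of hollow vortices, arXiv:2506.04093.
\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, \emph{J. Amer. Math. Soc.} 20 (2007), 829--930.
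\bibitem{CSsplash} D. Coutand and S. Shkoller, On the finite-time splash and splat singularities for the 3-D free-surface Euler equations, \emph{Comm. Math. Phys.} 325 (2014), 143--183.
\bibitem{Eggers} J. Eggers, M. A. Fontelos, D. Leppinen and J. H. Snoeijer, Theory of the collapsing axisymmetric cavity, \emph{Phys. Rev. Lett.} 98 (2007), 094502.
\bibitem{Gordillo} J. M. Gordillo, A. Sevilla, J. Rodr\'iguez-Rodr\'iguez and C. Mart\'inez-Baz\'an, Axisymmetric bubble pinch-off at high Reynolds numbers, \emph{Phys. Rev. Lett.} 95 (2005), 194501.
\bibitem{Grenier} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000), 1067--1091.
\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor, Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations, arXiv:2309.05625.
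\bibitem{Lindblad} H. Lindblad, Well-posedness for the linearized motion of an incompressible liquid with free surface boundary, \emph{Comm. Pure Appl. Math.} 56 (2003), 153--197.
\bibitem{LY1} T. Luo and S. Yang, Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow, arXiv:2610.23605.
\bibitem{LY2} T. Luo and S. Yang, Cavity collapse and vorticity gradient blow-up in free-boundary Euler flow, arXiv:2611.16868.
\bibitem{Merle} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990), 223--240.
\bibitem{MoriOhm} Y. Mori and L. Ohm, Accuracy of slender body theory in approximating force exerted by thin fiber on viscous fluid, \emph{Stud. Appl. Math.} 147 (2021), 127--179.
\bibitem{Ohm} L. Ohm, On an angle-averaged Neumann-to-Dirichlet map for thin filaments, arXiv:2308.06592.
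\bibitem{Schmidt} L. E. Schmidt, N. C. Keim, W. W. Zhang and S. R. Nagel, Memory-encoding vibrations in a disconnecting air bubble, \emph{Nature Physics} 5 (2009), 343--346.
\bibitem{Schweizer} B. Schweizer, On the three-dimensional Euler equations with a free boundary subject to surface tension, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 22 (2005), 753--781.
\bibitem{SZ1} J. Shatah and C. Zeng, Geometry and a priori estimates for free boundary problems of the Euler equation, \emph{Comm. Pure Appl. Math.} 61 (2008), 698--744.
\bibitem{SZ2} J. Shatah and C. Zeng, Local well-posedness for fluid interface problems, \emph{Arch. Ration. Mech. Anal.} 199 (2011), 653--705.
\end{thebibliography}
\end{document}
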